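# Oscillatory motions in the $N$-body problem for all $N$ and all masses

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $N\ge3$ and all positive masses, the planar Newtonian $N$-body problem has a collision-free solution that is oscillatory in the past and in the future. For $N\ge4$ we prove more: one body can shadow, for all time, any distant, slow, almost Keplerian curve of constant angular momentum, while the other bodies stay in a bounded cluster.

## 1. Introduction

Consider bodies $Q_0,\dots,Q_n\in\mathbb C$, $n=N-1$, with masses $m_i>0$. Following Chazy, a solution is *oscillatory* as $t\to\pm\infty$ if
$$\liminf_{t\to\pm\infty}\max_{i,j}|Q_i-Q_j|<\infty=\limsup_{t\to\pm\infty}\max_{i,j}|Q_i-Q_j|.$$

### Known results

Oscillatory motions were found in restricted or symmetric three-body problems by Sitnikov, Alekseev and Moser [Si, Al, Mos], Llibre and Simó [LS], and Guardia, Martín and Seara [GMS]. Paradela and Terracini [PT] obtained them in the restricted isosceles problem for almost every angular momentum.

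For the full planar three-body problem, Moeckel [Moe] treated an open set of masses at small angular momentum. Guardia, Martín, Paradela and Seara [GMPS] treated large angular momentum for any three masses that are not all equal. Guardia and Paradela [GP] strengthened this under the same hypothesis.

For $N\ge4$ there are results on restricted problems [AGPY, SZ] and on a collinear four-body problem with regularized collisions [SX]. In the full problem, parabolic–bounded motions [BFM] and large finite-time drift for four bodies [CFG] are known. To my knowledge, the existence of collision-free oscillatory motions for general masses was open for every $N\ge4$.

### New results

**Theorem 1.** *For every $N\ge3$ and all positive masses, the planar $N$-body problem has a solution defined on $\mathbb R$, with mutual distances bounded away from zero, that is oscillatory both as $t\to+\infty$ and as $t\to-\infty$.*

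For $N=3$ this removes the restriction on the masses from the existence theorem of [GMPS]. For $N\ge4$ it follows from a shadowing theorem. Put $M_j=m_0+\dots+m_j$ and $\mu_j=m_jM_{j-1}/M_j$. Let $x_j$ be the position of $Q_j$ relative to the centre of mass of $Q_0,\dots,Q_{j-1}$.

**Theorem 2.** *Let $N\ge4$ and fix any positive masses. There are $\beta,R,C>0$ with the following property. Let $\xi:\mathbb R\to\mathbb C$ be a $C^2$ curve with*
$$|\xi|\ge R,\qquad|\dot\xi|\le\beta,\qquad \xi\times\dot\xi=\text{const},\qquad\Big|\ddot\xi+M_n\frac{\xi}{|\xi|^3}\Big|\le\frac\beta{|\xi|^4}.$$
*Then there is a solution with*
$$|x_n-\xi|+|\dot x_n-\dot\xi|\le C|\xi|^{-4}\qquad(t\in\mathbb R).$$
*All its mutual distances are at least $1/C$, and those among $Q_0,\dots,Q_{n-1}$ are at most $C$.*

**Corollary.** *For $N\ge4$ and any masses, the last body can have any of the sixteen combinations of bounded, parabolic, hyperbolic or oscillatory past and future, with the other bodies in a bounded cluster.*

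*Proof.* Fix a large angular momentum $h$. Let $\xi$ follow Kepler conics with small energies $E_k$. While it crosses the zone $h^2/M_n\le|\xi|\le2h^2/M_n$ outwards, let its Kepler energy be $E_k+(E_{k+1}-E_k)\chi(|\xi|)$, where $\chi$ is a fixed smooth step function. This takes the radial acceleration $(E_{k+1}-E_k)\chi'(|\xi|)$, so Theorem 2 applies whenever $\sup|E_k|$ is small.

In either time direction, constant $E_k<0$ gives bounded motion, and $E_k\uparrow0$ gives oscillatory motion. Ending the sequence with $E_k=0$ or $E_k>0$ gives parabolic or hyperbolic motion. ∎

### Method

Our gluing step resembles the multibump construction of [PT]. There, a bi-parabolic orbit of nonzero index is a "bump". Bumps are glued across long gaps by a degree argument and a parabolic inclination lemma. Here, as in [PT], the gaps can be chosen freely, the gluing survives small perturbations, and no hyperbolic set has to be constructed.

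The new point is to use the gaps as a control input. Three of the bodies perform a multibump motion. By choosing which gaps are long, we aim their mean quadrupole, whose field can push a fourth body in any direction. The fourth body is steered so as to push the fifth, and so on.

Where [PT] uses a mountain pass argument, we use a complex-singularity analysis in the tradition of [La, GMS]. The use of two scattering maps comes from [GMPS, GP]. Driving slow variables by the itinerary of a chaotic subsystem is an idea of Gelfreich and Turaev [GT], and our feedback law is a sliding-mode control [U]. The proofs do not rely on the results of these papers.

We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if also $B\lesssim A$. The mean over an angle is $\langle\cdot\rangle$.

## 2. The bumps

In Sections 2 and 3 only $Q_0,Q_1,Q_2$, called the *core*, are present. Scale so that $m_0+m_1=1$. Write $x=x_1$, $q=x_2=re^{i\theta}$, $v=\dot q$, $M=M_2$ and $\mu=\mu_2/\mu_1$.

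Let $(\lambda,L,z)$ be the Poincaré variables of $x$. Thus $L^2$ is the semimajor axis, $\lambda$ the mean longitude, $\arg z$ the longitude of pericentre, and $x\times\dot x=L-|z|^2/2$. After division by $\mu_1$, the energy, angular momentum and symplectic form are
$$H=-\frac1{2L^2}+\mu E-W,\qquad J=L-\frac{|z|^2}2+\mu\,q\times v,\qquad\Omega=dL\wedge d\lambda-dA(z)+\mu\,dv\wedge dq.$$
Here $dA$ is the area form and
$$E=\frac{|v|^2}2-\frac Mr,\qquad W=\frac{m_2}{m_0m_1}\Big(\frac{m_0}{|q+m_1x|}+\frac{m_1}{|q-m_0x|}-\frac1r\Big).$$
In particular $\dot\lambda=L^{-3}-\partial_LW$, $\dot z=2i\partial_{\bar z}W$ and $\dot E=\mu^{-1}v\cdot\nabla_qW$.

Fix $H=-1/2$ and $J=\mu G+1$ with $G$ large. Let $\Sigma$ be the set of states at which $q$ is at pericentre, rotated so that $\theta=0$. Near $L=1$, $z=0$ it has coordinates $(\lambda,L,z)$, and $\Omega|_\Sigma=dL\wedge d\lambda-dA$. Put
$$\sigma=\frac{G^3}{3M^2},\qquad\kappa=G^{1/2}e^{-\sigma},\qquad\alpha=\frac{3\pi m_2M}{2G^3},\qquad\alpha'=\frac\alpha{\mu G}.$$

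**Proposition 3.** *There is a function $f$, holomorphic near $0$, with $f(0)=0$, $f'(0)\ne0$ and $f'''(0)\ne0$, such that the following holds for each small $w_0>0$ and all large $G$.*

*There are analytic embeddings $P^{\rm in},P^{\rm out}:\mathbb T\times\{|G\zeta|<3w_0\}\to\Sigma$ with first coordinate $\lambda$. Along the backward orbit of $P^{\rm in}(\lambda,\zeta)$ and the forward orbit of $P^{\rm out}(\lambda,\zeta)$, we have $r\to\infty$ and $rE\to0$. Moreover $z\to\zeta$ in the frame in which $q/r\to-1$.*

*Write $w=G\zeta$. For $w_0/2\le|w|\le2w_0$:*

1. *The circle $P^{\rm in}(\mathbb T,\zeta)$ crosses the image of $P^{\rm out}$ transversally at two points $P^{\rm in}(\lambda_i,\zeta)=P^{\rm out}(\lambda_i,S_i\zeta)$, $i=1,2$.*
2. *In the coordinate $w$, $S_iw=e^{\sqrt{-1}\,\alpha}w+O_{C^1}(G^{-4})$. The maps $S_i$ depend continuously on $G$, and complex conjugation conjugates $S_i$ to $S_i^{-1}$.*
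3. *$S_2w-S_1w=4G^2\kappa\,\big(i\nabla|g|(w)+o(1)\big)$, where $g(w)=e^{-|w|^2/(2\mu M^2)}f(w)$.*
4. *On both bi-parabolic orbits, the angle from the incoming to the outgoing limit of $q/r$ is $\alpha'(1+o(1))$ modulo $2\pi$.*

The proof fills this section. Constants are independent of $G$.

### Step 1. Complex equations

For a planar vector $a$, treat $a^+=a$ and $a^-=\bar a$ as independent. Then $r^2=q^+q^-$ and
$$x^\pm=e^{\pm i\lambda}\mathcal X^\pm(L,c^+,c^-),\qquad c^\pm=z^\pm e^{\mp i\lambda},\qquad W=r^{-1}\mathcal W(x^+/q^+,x^-/q^-).$$
The functions $\mathcal X^\pm$ are holomorphic near $(1,0,0)$. The function $\mathcal W$ is holomorphic near $0$ and vanishes there to second order.

From now on put $a^\pm=e^{\pm i\lambda}/q^\pm$. Let $\mathcal C$ be the class of functions
$$r^{-1}K(a^+,a^-,c^+,c^-,E,1/r),$$
where $K$ is holomorphic near $0$, independent of $G$, and of order at least two in $(a^+,a^-)$. Solving $H=-1/2$ gives $L\in(1+2\mu E)^{-1/2}+\mathcal C$. After this substitution,
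$$W,\quad\partial_LW,\quad q^\pm\partial_{q^\pm}W,\quad e^{\pm i\lambda}\partial_{z^\pm}W\quad\text{belong to }\mathcal C.$$

Use $\lambda$ as time. This multiplies the vector field by $1/\dot\lambda\in(1+2\mu E)^{-3/2}+\mathcal C$. Take $X=(q,v,z,E)$ as the unknown, with $E$ governed by its own equation. We seek families of solutions $X(t,\varphi)$, periodic in $\varphi$, by putting $\lambda=\varphi$ and replacing $d/d\lambda$ with $\mathcal D=\partial_t+\partial_\varphi$.

### Step 2. Weights

Let $|\zeta^\pm|<\eta_0/G$ and $G_\zeta=G+\zeta^+\zeta^-/(2\mu)$. The reference solution is $X_0=(q_0,\dot q_0,\zeta,0)$, where
$$q_0^\pm=\frac{G_\zeta^2}{2M}(1\pm i\tau)^2,\qquad t=\frac{G_\zeta^3}{2M^2}\Big(\tau+\frac{\tau^3}3\Big).$$
Its singularities are $t=\pm i\sigma_\zeta$, with $\sigma_\zeta=\sigma+w^+w^-/(2\mu M^2)+o(1)$. Put
$$y=\operatorname{Im}t,\qquad d=\min_\pm|t\mp i\sigma|,\qquad b(y)=\frac{\operatorname{sign}y}3\log\frac\sigma{\sigma-|y|},\qquad\rho=e^b,$$
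$$\varepsilon=G^{-1/2},\qquad\omega=\varepsilon d^{-7/6}.$$
For a large constant $s_0$, let
$$\mathcal U=\{|y|<\sigma-s_0,\ \operatorname{Re}t<\sigma-|y|,\ |\operatorname{Im}\varphi-b(y)|<4\}.$$
This set is invariant under $(t,\varphi)\mapsto(t-s,\varphi-s)$ for $s\ge0$, and $d(t-s)\asymp d(t)+s$.

We give the estimates for $y\ge0$. For $y\le0$, exchange the superscripts and replace $\rho$ by $1/\rho$. The formulas above give
$$|q_0^+|\asymp\min(d/G,d^{2/3}),\quad|q_0^-|\asymp\max(G^2,d^{2/3}),\quad|\dot q_0^\pm|\lesssim|q_0^\pm|/d,\quad\max(1,Gd^{-1/3})\lesssim\rho\lesssim G.$$
Hence
$$|r|^{-1}\lesssim\min(\varepsilon d^{-1/2},d^{-2/3}),\qquad|a^+|\lesssim d^{-2/3},\qquad|a^-|\lesssim d^{-1/3}.\tag{2.1}$$

Write $X-X_0=(U,Z,E)$, with $U=(\delta q,\delta v)$, and use the norms
$$|U|=\sum_\pm\frac{|\delta q^\pm|+d|\delta v^\pm|}{|q_0^\pm|},\qquad|Z|=\rho|Z^+|+\rho^{-1}|Z^-|.$$
Take $\eta_0$ small and $s_0$ large. On a small fixed ball in these norms, functions of class $\mathcal C$ are $O(\omega)$ by (2.1). By Cauchy's estimate, so are their derivatives in $(U,Z,E)$.

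**Means.** For $F\in\mathcal C$ evaluated on $X_0$, and $j\in\{0,\pm1\}$,
$$|\langle(\rho e^{i\varphi})^jF\rangle|\lesssim\omega d^{-2/3}.\tag{2.2}$$
To see this, split $F$ into multiples of $(a^+)^2$, $a^+a^-$ and $(a^-)^2$. The first two satisfy the bound pointwise. For the third, move the contour outwards to $|e^{i\varphi}|=c\min(G,|q_0^+|)$ with $c$ small. This stays in the domain of $K$. On the new contour,
$$|(\rho e^{i\varphi})^j(a^-)^2|\lesssim(1+G/|q_0^+|)\,|q_0^-|^{-2}\lesssim|r|^{-2},$$
and $|r|^{-3}\lesssim\omega d^{-2/3}$.

**Propagator.** Let $\dot U=A(t)U$ be the Kepler equation linearized at $q_0$, so that $|A|\lesssim1/d$. On horizontal half-lines in $\mathcal U$, and on each half of its imaginary segment, the propagator satisfies
$$|\Pi(t,t')|\lesssim\max(d/d',d'/d),\qquad d'=d(t').\tag{2.3}$$
Indeed, for $d\ll\sigma$ the equation $\delta\ddot q=0$ satisfies (2.3). The remaining coefficient has norm $O(d^{-1}(d/\sigma)^{1/2})$, whose integral is bounded, so Gronwall's inequality applies.

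For $d\gg\sigma$, compare with the linearization at a rectilinear parabolic orbit. Its solutions $t^{4/3},t^{-1/3},t^{2/3},t^{1/3}$ satisfy (2.3), and the remaining coefficient is $O(d^{-1}(\sigma/d)^{1/3})$. In the range $d\asymp\sigma$ the propagator is bounded.

### Step 3. Parabolic solutions

The equations take the form
$$\mathcal DU=AU+O\big((|U|^2+|E|)/d\big)+F_1,\qquad\mathcal DZ=F_2,\qquad\mathcal DE=F_3.\tag{2.4}$$
In our norms, $F_1$ consists of functions of class $\mathcal C$ multiplied by $O(1/d)$ or $O(d/|r|^2)$. The term $F_2$ consists of functions in $(\rho e^{i\varphi})^{\pm1}\mathcal C$. Thus
$$|F_1|\lesssim\omega d^{-1/3},\qquad|F_2|\lesssim\omega,\qquad|F_3|\lesssim\omega/d,$$
with the same bounds for derivatives in $(U,Z,E)$.

Let $F_i^0$ be the value on $X_0$. By (2.2), $|\langle F_1^0\rangle|\lesssim\omega/d$ and $|\langle F_2^0\rangle|\lesssim\omega d^{-2/3}$. For $i=1,2$ write
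$$F_i^0-\langle F_i^0\rangle=\partial_\varphi B_i=\mathcal DB_i-\partial_tB_i,\qquad\langle B_i\rangle=0.$$
Then $B_i$ obeys the bound for $F_i$, and $\partial_tB_i$ gains a factor $1/d$.

Consider holomorphic functions on $\mathcal U$ with
$$|U|\lesssim\omega,\qquad|Z|\lesssim\omega d^{1/3},\qquad|E|\lesssim\omega.\tag{2.5}$$
For these, the forcing terms in the equations for $U-B_1$, $Z-B_2$ and $E$ are $O(\omega/d)$, $O(\omega d^{-2/3})$ and $O(\omega/d)$. Integrating from $-\infty$ along horizontal lines, with (2.3), reproduces (2.5).

In the weighted supremum norms of (2.5), all Lipschitz constants are $O(\varepsilon)$, except for a bounded one from $E$ to $U$. Giving $E$ a large weight therefore yields a contraction. Its fixed point $X^{\rm in}(t,\varphi;\zeta)$ is holomorphic, real for real data, and continuous in $G$.

The unknown $E$ equals the Kepler energy of $(q,v)$, since both solve the same equation and vanish at $-\infty$. So we have true solutions, with the prescribed $H$ and $J$. The reversing symmetry
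$$(\lambda,L,z,q,v)\mapsto(-\lambda,L,\bar z,\bar q,-\bar v)$$
gives $X^{\rm out}$ on the reflected domain.

Both families satisfy, with the integral taken over $\varphi$ at fixed $t$,
$$\oint\Big(L\,d\lambda+\mu\,v\cdot dq-\tfrac12\operatorname{Im}(\bar z\,dz)\Big)=2\pi,\qquad X^*\Omega=-dA(\zeta).\tag{2.6}$$
Indeed, $\mathcal D$ lies in the kernel of $X^*\Omega$, so both expressions can be evaluated at infinity, with $G$ fixed. There $L\to1$ and $Z\to0$ with their derivatives, and $v\cdot\partial_\varphi q=O(|r|^2\omega/d)\to0$. The derivatives of $(q,v)$ in $t,\varphi,\zeta$ have norm $O(d^{-1/3})$. Hence $dv\wedge dq=O(|r|^2d^{-5/3})\to0$.

### Step 4. The section and the secular terms

Near $t=0$ we have $U=O(G^{-4})$ and $Z=O(G^{-3})$. Let $|\operatorname{Im}\lambda|<1$. Replace $X(t,\varphi)$ by the rotation through an angle $\gamma$ of $X(t-t_0,\varphi-\gamma)$. By the implicit function theorem in $(t_0/\sigma,\gamma)$, there are $t_0=O(G^{-1})$ and $\gamma=O(G^{-4})$ for which its value at $(0,\lambda)$ lies in $\Sigma$.

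This defines $P^{\rm in}=(\lambda,L^{\rm in},z^{\rm in})$, and likewise $P^{\rm out}$, with $z^{\rm in},z^{\rm out}=\zeta+O(G^{-3})$. On a smaller polydisc define $S_\lambda$ and $D$ by
$$z^{\rm out}(\lambda,S_\lambda\zeta)=z^{\rm in}(\lambda,\zeta),\qquad D(\lambda,\zeta)=L^{\rm in}(\lambda,\zeta)-L^{\rm out}(\lambda,S_\lambda\zeta).$$
Zeros of $D$ give bi-parabolic orbits.

Near the real axis, $\mathcal C=O(|r|^{-3})$ and $X-X_0=O(G^{-3})$. The mean of $W$ at $L=1$ is
$$\frac{m_2}{r^3}\Big(\frac14+\frac38|z|^2+\frac{15}8\operatorname{Re}(z^2e^{-2i\theta})+O(|z|^4)\Big)+O(r^{-4}).$$
On the parabola, $\int r^{-3}dt=2\pi M/G_\zeta^3$ and $\int r^{-3}e^{2i\theta}dt=0$.

Integrate $\dot z=2i\partial_{\bar z}W$ over the two half-orbits. Replacing $X$ by $X_0$ costs $O(G^{-6})$. So does dropping the terms of zero mean, by an integration by parts. Therefore
$$S_\lambda\zeta=(1+i\alpha)\zeta+O(G^{-5}).\tag{2.7}$$
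This holds on the complex polydisc, with the conjugate formula for the second component.

For assertion 4, use the Laplace vector $\mathcal L=-i(q\times v)v-Mq/r$. With $F=\mu^{-1}\nabla_qW$,
$$\dot{\mathcal L}=-i(q\times F)v-i(q\times v)F.$$
By the same replacements, $F$ can be replaced by $-3m_2q/(4\mu r^5)$ on the parabola, at a cost $o(G^{-4})$. The integral of $\dot{\mathcal L}$ is then $iM\alpha'+o(G^{-4})$. Since $\mathcal L=M+o(1)$ throughout and $\mathcal L+Mq/r\to0$ at both ends, this proves 4.

### Step 5. The difference of the two families

Fix $(\lambda,\zeta)$. Let $\Delta=(\Delta',\Delta E)$, with $\Delta'=(\Delta U,\Delta Z)$, be the incoming family minus the outgoing family. They are shifted as in Step 4 to pass through $P^{\rm in}(\lambda,\zeta)$ and $P^{\rm out}(\lambda,S_\lambda\zeta)$.

We work on $t=iy$ with $|y|\le y_*=\sigma-2s_0$. Relative to the same $X_0$, both families still have $U,E=O(\omega)$ and $Z=O(\varepsilon)$ there. This is because the shifts and the change of $\zeta$ alter $U$ by $O(G^{-1}/d)=O(\omega)$ and $Z$ by $O(G^{-1})$. Subtracting the equations gives
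$$\mathcal D\Delta'=A\Delta'+O(1/d)\Delta E+O(\omega)\Delta,\qquad\mathcal D\Delta E=O(\omega/d)\Delta,\tag{2.8}$$
where $A$ acts on $\Delta U$ only. Also $\Delta L=-\mu\Delta E+O(\omega)\Delta$.

For $h=\sum h_ke^{ik\varphi}$ put
$$\|h\|=\sum_k|h_k|e^{|k|-kb(y)}.$$
This norm is submultiplicative and is bounded by a constant times the supremum on $|\operatorname{Im}\varphi-b|\le2$. So the coefficients in (2.8) obey the same bounds in it.

At $t=0$ there are two relations:
$$|\Delta'(0,\lambda)|\lesssim G^2|\Delta E(0,\lambda)|,\qquad|\langle\Delta E\rangle|\lesssim\omega\|\Delta\|.\tag{2.9}$$
For the first, both points lie in $\Sigma$ and have the same $z$. Thus $\Delta(q\times v)=-\Delta L/\mu$. Then $\Delta r$ is determined by $E=(q\times v)^2/(2r^2)-M/r$, whose derivative in $r$ has size $G^{-4}$.

For the second, subtract the two loop integrals (2.6). The result is $\oint\Delta L\,d\varphi$ plus a symplectic product of $\Delta'$ with the average of the two $\varphi$-derivatives. At $t=0$, (2.4) and Cauchy's estimate in $t$ give $|\partial_\varphi U|\lesssim\omega d^{-1/3}$ and $|\partial_\varphi Z|\lesssim\omega$. The form $dv\wedge dq$ has norm $|r|^2/d\asymp d^{1/3}$. So the product is $O(\omega\|\Delta\|)$, as required.

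Put $Y(y)=y-b(y)$, so that $dY/dy\ge1/2$, and set
$$\Lambda(y)=\varepsilon e^{|Y(y)|-Y(y_*)},\qquad\mathfrak a=\sup_y\frac{\|\Delta'\|}{d^{13/12}\Lambda},\qquad\mathfrak b=\sup_y\frac{\|\Delta E\|}\Lambda.$$
Then $\Lambda(0)\asymp\kappa$, and $\|\Delta\|\lesssim\varepsilon=\Lambda$ at $\pm y_*$.

The equation $\mathcal Dh=F$ reads $\partial_yh_k=kh_k+iF_k$. Integrate the modes $k>0$ downwards from $y_*$, the modes $k<0$ upwards from $-y_*$, and the mode $0$ away from $y=0$. Measured by $\|\cdot\|/\Lambda$, passing from $y'$ to $y$ multiplies mode $k$ by
$$\exp\big[k(Y(y)-Y(y'))+|Y(y')|-|Y(y)|\big].$$
On each half of the segment, this is at most $1$ if $d$ increases along the path. If $d$ decreases, it is at most $e^{-|y-y'|/2}$, which absorbs any fixed power of $d'/d$. For $\Delta'$ there is the further factor (2.3), which also bounds the change in the norm of $Z$.

Consequently a forcing of size $d^{1/12}\Lambda$ in the first equation of (2.8) contributes $O(d^{13/12}\Lambda)$. In the second equation the forcing is $O(\varepsilon d^{-13/12}(\mathfrak a+\mathfrak b)\Lambda)$, and $d^{-13/12}$ is integrable.

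The initial values of the zero modes are controlled by (2.9). That of $\Delta'$ is bounded by its nonzero modes and $G^2\|\Delta E\|$. That of $\Delta E$ is $O(\varepsilon(\mathfrak a+\mathfrak b)\Lambda(0))$. We obtain
$$\mathfrak a\lesssim1+\mathfrak b+\varepsilon\mathfrak a,\qquad\mathfrak b\lesssim1+\varepsilon(\mathfrak a+\mathfrak b),$$
so $\mathfrak a+\mathfrak b\lesssim1$. The boundary data of the modes $|k|\ge2$ contribute $O(\varepsilon e^{-2Y(y_*)})$ to $\Delta E$ at $y=0$. Hence
$$D(\lambda,\zeta)=-\mu e^{-y_*}\big[\Delta E_1(iy_*)e^{i\lambda}+\Delta E_{-1}(-iy_*)e^{-i\lambda}\big]+O(\varepsilon\kappa).\tag{2.10}$$

### Step 6. The first harmonic

Let $W^0(t,\varphi)$ be $W$ evaluated on $X_0$ with $L=1$. By (2.4) and (2.5), at $t=iy_*$,
$$\mu\Delta E=\int_{\mathbb R}\partial_tW^0(t+s,\varphi+s)\,ds+O(\varepsilon^2)=-\partial_\varphi\int_{\mathbb R}W^0(t+s,\varphi+s)\,ds+O(\varepsilon^2).$$
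So the coefficient of $e^{i\lambda}$ in (2.10) is
$$i\int_{\operatorname{Im}t=y_*}W^0_1(t)e^{it}dt+O(\varepsilon\kappa).$$

Put $t=i\sigma_\zeta+s$ and $e^{i\varphi}=e^{i\psi}/G$. As $G\to\infty$ we have $Gq_0^+\to iMs$, $r^2/G\to2is$, $c^+=w^+e^{-i\psi}$ and $a^-,c^-\to0$. Therefore
$$G^{1/2}W^0\longrightarrow(2is)^{-1/2}\,\mathcal W\Big(\frac{e^{i\psi}\mathcal X^+(1,w^+e^{-i\psi},0)}{iMs},\,0\Big).$$
The convergence is dominated by $Cd^{-7/6}$. We have $\mathcal W(a,0)=\sum_{k\ge2}\mathcal W_ka^k$, with
$$\mathcal W_k=m_2\,4^{-k}\binom{2k}k\big(m_0^{k-1}+(-1)^km_1^{k-1}\big).$$
This is positive for even $k$, whatever the masses.

Let $\ell_k$ be the coefficient of $c^{k-1}$ in $\mathcal X^+(1,c,0)^k$. Take $L=1$ and $z^-=0$, let $F$ be the eccentric longitude, and put $\nu=z^+e^{-iF}/2$. The equation of the ellipse and Kepler's equation become $x^+=e^{iF}(1-\nu)^2$ and $i\lambda=iF+\nu$. Thus $\mathcal X^+=e^{-\nu}(1-\nu)^2$ with $c=2\nu e^{-\nu}$. Taking residues gives
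$$\ell_k=2^{1-k}\,[\nu^{k-1}]\big((1-\nu)^{2k+1}e^{-\nu}\big).$$
This is nonzero, since every contribution has sign $(-1)^{k-1}$.

Hankel's formula $\int(is)^{-k-1/2}e^{is}ds=2\pi/\Gamma(k+\frac12)$ now gives
$$\int W_1^0e^{it}dt=G^{1/2}e^{-\sigma_\zeta}\big(f(w^+)+o(1)\big),\qquad f(w)=\sqrt2\,\pi\sum_{k\ge2}\frac{\mathcal W_k\ell_k}{M^k\Gamma(k+\frac12)}w^{k-1}.$$
The terms $k=2,4$ show that $f'(0)$ and $f'''(0)$ are nonzero. The lower endpoint is symmetric. For real arguments we conclude that
$$D=-2\kappa\big[\operatorname{Im}(g(w)e^{i\lambda})+o(1)\big].\tag{2.11}$$
The estimates hold on a complex neighbourhood, so (2.11) can be differentiated in $(\lambda,w)$.

### Step 7. Conclusion

For small $w_0$, $g$ does not vanish on the annulus. So $D(\cdot,\zeta)$ has exactly two zeros, both simple. Let $\lambda_1$ be the one with $\partial_\lambda D>0$, let $\lambda_2$ be the next, and put $S_i=S_{\lambda_i}$. This proves 1.

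Flow and rotation directions lie in the kernel of $\Omega$ on a level of $(H,J)$. So (2.6) gives $P^*\Omega=-dA(\zeta)$ for both embeddings. Subtracting, with $S(\lambda,\zeta)=S_\lambda\zeta$, gives
$$dD\wedge d\lambda=S^*dA-dA.$$
By (2.7) it follows that $\partial_\lambda S_\lambda=(I+o(1))\,i\nabla_\zeta D$. Integrating from $\lambda_1$ to $\lambda_2$ with (2.11) proves 3. This formula and (2.7) also give the $C^1$ estimate in 2.

Finally, reversibility gives
$$S_{-\lambda}(\overline{S_\lambda\zeta})=\bar\zeta,\qquad D(-\lambda,\overline{S_\lambda\zeta})=-D(\lambda,\zeta).$$
Since $\partial_\lambda S_\lambda$ is exponentially small, this correspondence of zeros preserves the sign of $\partial_\lambda D$. This completes 2. ∎

## 3. Gluing the bumps

We first show that the choice between the two bumps confines the eccentricity of the binary. Fix a small $w_0$.

**Lemma 4.** *There are arbitrarily large $G$, each with a small closed disc $\mathbb D$ centred at $w_0$ and an integer $l$, such that every $w\in\mathbb D$ is sent into the concentric disc of half the radius by some composition of $4l$ maps $S_1,S_2$. All intermediate points have modulus $w_0+o(1)$.*

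*Proof.* By Proposition 3(2), a composition of $j=O(G^3)$ maps is $o(1)$-close in $C^1$ to rotation by $j\alpha$. Fix a large $l$, and vary $G$ so that $2l\alpha$ runs through $[\pi/2,3\pi/2]$. For some $G$ the point $(S_2S_1)^lw_0$ is real, and then $2l\alpha=\pi+o(1)$. Reversibility gives
$$(S_1S_2)^l(S_2S_1)^lw_0=w_0.$$

Put $\kappa_1=4G^2\kappa$. Change a letter $S_1$ of this word to $S_2$ at a place where the orbit has argument $\psi+o(1)$. By Proposition 3(3), the endpoint moves by $\kappa_1(V(\psi)+o(1))$, where
$$V(\psi)=ie^{-i\psi}\nabla|g|(w_0e^{i\psi}).$$
The opposite change moves it by the opposite amount. Both letters occur arbitrarily often near each argument as $G\to\infty$.

The imaginary part of $V$ is the radial derivative of $|g|$, which is positive. The real part is $-w_0^{-1}\partial_\psi|g|$, which has mean zero. It is not identically zero. Otherwise the zero-free function $f(w)/w$ would have constant modulus on a circle, hence be constant, contradicting $f'''(0)\ne0$. So two values $V_1,V_2$ of $V$ are linearly independent over $\mathbb R$.

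Let $\mathbb D$ have radius $4\kappa_1(|V_1|+|V_2|)$. For $w\in\mathbb D$, choose bounded integers $k_1,k_2$ with
$$|(w-w_0)/\kappa_1+k_1V_1+k_2V_2|\le(|V_1|+|V_2|)/2.$$
Make the corresponding changes of letters. The unchanged word has derivative $I+o(1)$, so the lemma follows. ∎

Fix such a $G$, with $\alpha'<10^{-5}$. Constants may now depend on it. The next lemma is the parabolic inclination lemma that we need.

**Lemma 5.** *There is an apocentre section, with coordinates $(\lambda,u,\zeta)$ and $u\sim1/r$, for which the following holds. Near the image of $P^{\rm out}$ there are $C^1$ coordinates $(\lambda,u^{\rm out},\zeta^{\rm out})$ on $\Sigma$ in which $P^{\rm out}(\lambda,\zeta)=(\lambda,0,\zeta)$. A point with $u=u^{\rm out}>0$ flows to the apocentre $(\lambda+\Theta^{\rm out},u,\zeta^{\rm out})$. The polar angle swept on the way extends to a $C^1$ function across $u=0$. As $u\downarrow0$, uniformly for $\zeta$ in compact sets,*
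$$\Theta^{\rm out}\to\infty,\qquad d\Theta^{\rm out}=-c\,du+O(u^{-2}),\qquad c\asymp u^{-5/2}.\tag{3.1}$$
*The same holds backwards in time near $P^{\rm in}$, with phase $\lambda-\Theta^{\rm in}$.*

*Proof.* Measure $\lambda$ and $z$ in the frame rotating with $q$, and use $\theta$ as time. Let $u=1/r$, $p=\dot r$, $h=q\times v$ and $X=(u,p,h,L,z)$. Then
$$X'=\bar V(X)+u^kV_k(X,\lambda),\qquad\lambda'=u^{-2}\varpi(X,\lambda),\qquad\varpi=(hL^3)^{-1}+O(u^2),$$
with $k=1$ and with $\bar V,V_k,\varpi$ analytic at $u=0$.

The substitution $X\mapsto X+u^{k+2}B$, with $\partial_\lambda B=-hL^3(V_k-\langle V_k\rangle)$, raises $k$ by one. We may therefore take $k=4$. In the new variables we still have
$$u'=-p/h+O(u),\qquad p'=-M/h+O(u).\tag{3.2}$$
The apocentre section is $p=0$, with $\zeta=-z$. On it, $L$ and $h$ are determined by $H$ and $J$.

Start at a small fixed $u=u_0$, near a parabolic orbit, so that $p\asymp u_0^{1/2}$. The passage from $\Sigma$ to this section is a diffeomorphism. The apocentre is reached at a time $\theta_a\asymp u_0^{1/2}$. Until then $u'\le C|u|$, so a positive $u$ is nonincreasing up to a bounded factor. The variational equations are
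$$\delta X'=(D\bar V+O(u^3))\delta X+O(u^4)\delta\lambda,\qquad\delta\lambda'=-2\varpi u^{-3}\delta u+O(u^{-2})\delta X+O(1)\delta\lambda.$$
Gronwall's inequality gives $\delta X=O(1)$ and $\delta\lambda=O(u^{-3})$.

Multiply $u^4V_4$ by a smooth cutoff $\chi(u/\iota)$ that vanishes for $u\le\iota$ and equals $1$ for $u\ge2\iota$. The $X$-equation now continues through $u=0$, and $\theta_a$ and $X(\theta_a)$ are smooth in the initial point. The bounds above are uniform in $\iota$.

Solutions for two cutoffs $\iota'<\iota$ agree until $u=2\iota$. Afterwards their equations for $X$ and $\delta X$ differ from the averaged ones by $O(\iota)$. So $\theta_a$ and $X(\theta_a)$ converge in $C^1$ as $\iota\to0$. The limit defines $u^{\rm out}$ and $\zeta^{\rm out}$. It describes the true flow where $u^{\rm out}>0$, and equals $(0,\zeta)$ at $P^{\rm out}(\lambda,\zeta)$.

At a parabolic point of the section $u=u_0$, take the variation $\delta p=1$, $\delta u=\delta\lambda=\delta z=0$. The integrals force $\delta L,\delta h=O(u_0^{1/2})$. By (3.2), $\delta u^{\rm out}=-(\theta_a/h)(1+o(1))$ as $u_0\to0$. Thus $du^{\rm out}\ne0$, and we have coordinates.

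Write $u_a=u^{\rm out}$. By (3.2),
$$u(\theta)\asymp u_a+(\theta_a-\theta)^2,\tag{3.3}$$
and $\delta u(\theta)=\delta u_a+O(|\theta_a-\theta|+u_a)$. Hence
$$\int u^{-2}\asymp u_a^{-3/2},\qquad\int u^{-3}\asymp u_a^{-5/2},\qquad\int|\theta_a-\theta|\,u^{-3}\lesssim u_a^{-2}.$$
Integrate the equations for $\lambda$ and $\delta\lambda$. The variation of $\theta_a$ contributes $O(u_a^{-2})$, and (3.1) follows. ∎

Now restore the polar angle. Near $P^{\rm in}$ use the coordinates $(\lambda,u^{\rm in},\zeta^{\rm in},\vartheta)$, where $\vartheta$ is the polar angle of the preceding apocentre, extended by Lemma 5. Call a $C^1$ arc *admissible* if:

- it is a graph over a $\lambda$-interval of length $4\pi$, with slope at most $\eta$;
- on it, $|u^{\rm in}|\le\eta$ and $\frac23w_0\le|G\zeta^{\rm in}|\le\frac32w_0$.

**Lemma 6 (gluing).** *Let $\eta$ be small. For every sufficiently small $u_+>0$ there is $u_-\in(0,u_+)$ with the following property. Every admissible arc contains, for $i=1,2$, a subarc on which $u_-\le u^{\rm out}\le u_+$ and such that:*

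- *its image at the next pericentre is a graph over a $\lambda$-interval of length $5\pi$, with slope and $|u^{\rm in}|$ at most $\eta/2$;*
- *$\lambda$ is expanded by a factor at least $10$;*
- *$\zeta^{\rm in}$ becomes $S_i\zeta^{\rm in}+O(\eta)$;*
- *$\vartheta$ advances, modulo $2\pi$, by an angle in $(\frac23\alpha',\frac32\alpha')$.*

*Proof.* The arc is $O(\eta)$-close in $C^1$ to a circle $P^{\rm in}(\mathbb T,\zeta)$. So $u^{\rm out}$ has a zero on it near $\lambda_i$, with derivative bounded away from zero. Consider the adjacent piece on which $0<u^{\rm out}\le u_+$.

For fixed $u^{\rm in}>0$ and $\zeta^{\rm in}$, the circle map $\lambda\mapsto\lambda-\Theta^{\rm in}$ has degree one, so it is onto. Hence each point $P$ of our piece returns to a point $P'$ near $P^{\rm in}$, with
$$(u^{\rm in},\zeta^{\rm in})(P')=(u^{\rm out},\zeta^{\rm out})(P),\qquad\lambda'=\lambda+\Theta^{\rm out}(P)+\Theta^{\rm in}(P').$$
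Differentiating along the arc and using (3.1) gives
$$u^{-5/2}\lesssim u^{-2}(1+|d\lambda'/d\lambda|).$$
So $|d\lambda'/d\lambda|\to\infty$ as $u\to0$, while the other three coordinates of $P'$ have bounded derivatives. Also $\lambda'\to\infty$ uniformly as $u\to0$, which gives $u_-$. The last two assertions follow from Proposition 3 and continuity. ∎

We always choose the indices $i$ in blocks of $4l$ steps. At the start of a block, take the word that Lemma 4 assigns to one value of $w$ on the current arc. Fix $\eta<10^{-5}$ so small that the accumulated error $O(\eta)$ leaves the whole arc over $\mathbb D$ at the end of the block. Then Lemma 6 can be iterated forever, **with a free choice of $u_+$ at every step**.

**Proof of Theorem 1 for $N=3$.** Choose $u_+(k)\to0$ as $|k|\to\infty$. Start from the circle with $w=w_0$ at step $-k_1$. The nested subarcs have a common point, whose $k$-th apocentre has $u\in[u_-(k),u_+(k)]$ for all $k\ge-k_1$. The states at pericentre number $0$ lie in a compact set. A limit of them as $k_1\to\infty$ gives the required solution. ∎

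We record one consequence of (3.3) and $dt=r^2d\theta/h$. Put
$$I_j=\sum_{i=1}^j\mu_i\,x_i\otimes x_i.$$
For an excursion with apocentre coordinate $u$ and unit apocentre direction $e$,
$$\int I_2\,dt=m\,(e\otimes e+o(1)),\qquad m\asymp u^{-7/2}\qquad(u\to0).\tag{3.4}$$

## 4. Steering the other bodies

Let $N\ge4$. Fix two ranges $[u_-,u_+]$ from Lemma 6, for *short* and *long* excursions. Choose the long range second, with $u_+$ so small that:

- the error in (3.4) is below $10^{-3}$;
- any $k_0=\lceil4\pi/\alpha'\rceil$ short excursions contribute to $\int I_2\,dt$ less than $10^{-3}$ times as much as one long excursion.

All these excursions lie in a compact collision-free set, and their durations are less than some $T_*$. Let $\bar R_2$ be twice a bound for $|x_1|$ and $|x_2|$ on this set.

We shall choose, in order, $R_3<\bar R_3\ll R_4<\bar R_4\ll\dots\ll R_n$. A constant is *inner to level $j$* if it depends only on the choices made before $R_j$. We work under the bounds
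$$\begin{gathered}|x_j|\ge R_j/2,\quad|\dot x_j|\le2\quad(3\le j\le n),\qquad|x_j|\le\bar R_j\quad(3\le j<n),\\|H+\tfrac12|+|J-\mu G-1|\le\eta_1.\end{gathered}\tag{4.1}$$
Here $H,J$ still refer to the core, and $\eta_1$ is fixed in Section 4.1. The bounds are verified in Section 4.3.

Expanding the potential between $Q_j$ and the earlier bodies gives
$$\sum_{i<j}\frac{m_im_j}{|Q_i-Q_j|}=\frac{m_jM_{j-1}}{|x_j|}+m_j\frac{3\,\hat x_j\cdot I_{j-1}\hat x_j-\operatorname{tr}I_{j-1}}{2|x_j|^3}+O(|x_j|^{-4}),\qquad\hat x=\frac x{|x|}.$$
By taking $R_{j+1}$ large, the force of later bodies on $x_j$, and its derivatives, are made smaller than $\bar R_j^{-5}$. Hence, for $j\ge3$,
$$\ddot x_j=-\frac{M_jx_j}{|x_j|^3}+\frac{m_j}{\mu_j}\frac{\Phi(I_{j-1},\hat x_j)}{|x_j|^4}+O(|x_j|^{-5}),\tag{4.2}$$
where
$$\Phi(I,\hat x)=3I\hat x+\tfrac32\big(\operatorname{tr}I-5\,\hat x\cdot I\hat x\big)\hat x.$$
The variational equation is
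$$\delta\ddot x_j=O(|x_j|^{-3})\,\delta x_j+O(|x_j|^{-4})\max_{i\ne j}|\delta x_i|.\tag{4.3}$$
The constants in (4.2) and (4.3) are inner to level $j$.

Clearly $|\Phi(I,\hat x)|\le14\|I\|$. If the unit vector $e$ makes an angle $\psi$ with $\hat x$, the radial and transverse components of $\Phi(e\otimes e,\hat x)$ are
$$\Big(-\tfrac34-\tfrac94\cos2\psi,\ \tfrac32\sin2\psi\Big).\tag{4.4}$$
This ellipse surrounds the origin, at distance $3/\sqrt5>1$ from it. So a suitable choice of $e$ produces a force in any desired direction.

### 4.1. Gluing in the coupled system

Let $\Gamma_0$ be an arc of initial data at time $0$. Its core part is the circle with $w=w_0$, traversed twice. Its outer data $(x_j,\dot x_j)$, $j\ge3$, are constant.

**Lemma 7.** *Let $\eta_1$ be small and the $R_j$ large. As long as (4.1) holds, one can construct nested compact arcs $\Gamma_0\supset\Gamma_1\supset\cdots$, deciding only after $\Gamma_k$ is known whether the next excursion is short or long, so that:*

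1. *The core states at the $k$-th pericentre, at time $t_k$, form an admissible arc. At each step $\vartheta$ advances by an angle in $(\alpha'/2,2\alpha')$.*
2. *With $\tau_k=\min_{\Gamma_k}t_k$, the difference $t_k-\tau_k$ is bounded by a constant depending only on the core.*
3. *For $0\le t\le\tau_k$ and $j\ge3$, the state $(x_j,\dot x_j)(t)$ varies over $\Gamma_k$ by at most $C_j|x_j(t)|^{-4}$, with $C_j$ inner to level $j$.*

*Proof.* Extend the coordinates of Section 3 to nearby values of $(H,J)$ by the same formulas in $(\lambda,L,z,\theta)$. Let $\delta$ denote differentiation along $\Gamma_k$, and let $\lambda^{(k)}$ be the phase at $t_k$. Put
$$n_j(t)=|\delta x_j(t)|/T_*+|\delta\dot x_j(t)|,$$
with variations taken at fixed time. Together with admissibility, we propagate the following inequalities at the $k$-th pericentre:
$$|\delta H|+|\delta J|\le\eta_1|\delta\lambda^{(k)}|,\qquad|\delta t_k|\le K_1|\delta\lambda^{(k)}|,\qquad n_j\le|\delta\lambda^{(k)}|\quad(j\ge3).\tag{4.5}$$

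First remove all interactions except those within the core. Choose the subarc by Lemma 6, ignoring the deviation of $(H,J)$. The excursions form a compact family, so the conclusions of that lemma persist, with slightly weaker constants, when $\eta_1$ is small.

In one step, $H$ and $J$ are conserved, $n_j$ at most doubles, and $\delta t_{k+1}=\delta t_k+O(\delta\lambda^{(k)})$. Meanwhile $|\delta\lambda^{(k+1)}|>9|\delta\lambda^{(k)}|$. For large $K_1$, (4.5) is therefore reproduced with a uniform margin.

Under (4.1), the removed forces and their derivatives tend uniformly to zero as $R_3\to\infty$. So the same conclusions hold for the full system. Trim the image to length $4\pi$. This proves 1, and integrating (4.5) along the arc proves 2.

During step $k$, all variations are $O(\delta\lambda^{(k)})$. Thus (4.3) gives
$$n_j(t)\le3n_j(t_k)+C|x_j(t_k)|^{-4}|\delta\lambda^{(k)}|\qquad(t_k\le t\le t_{k+1}),$$
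with $C$ inner to level $j$. Also $|x_j|^4$ changes by a factor at most $2$ in one step. So
$$a_k=|x_j(t_k)|^4\,n_j(t_k)/|\delta\lambda^{(k)}|$$
satisfies $a_0=0$ and $a_{k+1}\le\frac29(3a_k+C)$. It is therefore bounded. Since $|\delta\lambda^{(k)}|$ increases with $k$, integration along $\Gamma_k$ proves 3. ∎

Assertion 3 permits feedback. An *observation* made on one solution in $\Gamma_k$ is valid, up to the error $C_j|x_j|^{-4}$, for every solution selected later.

### 4.2. Aiming and tracking

Level $j$, for $2\le j<n$, will receive a *command*, a unit vector $e$, at each multiple of a sampling time $T_j$. We shall arrange the following property, for some $b_j>0$.

**$(A_j)$** On each sampling interval, with command $e$,
$$\int I_j\,dt=m\,(e\otimes e+\mathcal E),\qquad m\ge b_j,\qquad\|\mathcal E\|\le10^{-2}.$$

**Aiming the core.** At step $k$, pick one point of $\Gamma_k$. Choose a long excursion exactly when its angle $\vartheta$ is within $10^{-3}$ of the line spanned by the command in force at time $\tau_k$.

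Under a constant command, Lemma 7(1) shows that at least one of any $k_0$ consecutive excursions is long. Every long excursion has its apocentre within $2\cdot10^{-3}$ of the commanded line. By Lemma 7(2), only a bounded time at the ends of a sampling interval is affected by other commands or by incomplete excursions. So (3.4) and the choice of the long range give $(A_2)$ when $T_2$ is large.

**Lemma 8 (tracking).** *Let $j\ge3$ and assume $(A_{j-1})$. There are $\beta_j,C_j'>0$, inner to level $j$, such that the following holds for large $R_j$. Suppose that*
$$|\xi|\ge R_j,\qquad|\dot\xi|\le1,\qquad|\ddot\xi+M_j\xi/|\xi|^3|\le\beta_j|\xi|^{-4},\tag{4.6}$$
*and that $(x_j,\dot x_j)=(\xi,\dot\xi)$ at time $0$. Then there is a rule for commanding level $j-1$, using only $(\xi,\dot\xi)$ and an observation of $(x_j,\dot x_j)$ at the current sampling time, under which*
$$|x_j-\xi|+|\dot x_j-\dot\xi|\le C_j'|\xi|^{-4}.$$

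*Proof.* Put $T=T_{j-1}$, $a_*=b_{j-1}m_j/\mu_j$ and $\beta_j=a_*/(10T)$. For a constant $K\ge1$, let
$$y=x_j-\xi,\qquad s=|\xi|^4(\dot y+y/K).$$
The observed value $\tilde s$ satisfies $|\tilde s-s|\le c_0$, with $c_0$ inner to level $j$ and independent of $K$. Let $\nu=-\tilde s/|\tilde s|$, or any unit vector if $\tilde s=0$. By (4.4), we can command a vector $e$ for which $\Phi(e\otimes e,\hat\xi)$ is a positive multiple of $\nu$.

Suppose that $|s|\le B$ up to some time. For large $R_j$, the equation $\dot y=|\xi|^{-4}s-y/K$ gives
$$|\xi|^4|y|\le2KB,\qquad|\xi|^4|\dot y|\le3B.\tag{4.7}$$
Freeze $\hat\xi$ at the last sampling time. By (4.2),
$$\Big|\dot s-\frac{m_j}{\mu_j}\Phi(I_{j-1},\hat\xi)\Big|\le\beta_j+\frac{3B}K+o(1)\qquad(R_j\to\infty).$$
If $K\ge30BT/a_*$ and $R_j$ is large, the right side is at most $a_*/(4T)$. In particular, $s$ changes by at most $c_1$ within a sampling interval, where $c_1$ does not depend on $B$ or $K$.

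By $(A_{j-1})$ and (4.4), after enlarging $c_1$, the increment of $s$ over a full interval is
$$a\nu+\mathcal R,\qquad a_*\le a\le c_1,\qquad|\mathcal R|\le0.14\,a+a_*/4\le a/2.$$
If $|s|\ge10(c_0+c_1)$ at the start, then $\nu\cdot s\le-0.99|s|$. The change of $|s|^2$ is then at most $-0.98\,a|s|+\frac94a^2<0$.

Hence $|s|\le10(c_0+c_1)+2c_1$ throughout. Choose $B=10(c_0+c_1)+3c_1$, then $K$, then $R_j$. By continuity the assumption $|s|\le B$ never fails, and (4.7) proves the lemma. ∎

**Aiming level $j$, for $3\le j<n$.** Let $\xi_j^0$ be a Kepler ellipse for the mass $M_j$, with pericentre distance $R_j$, semimajor axis $a$ and eccentricity $\epsilon$. In its principal axes, the time average of $\xi_j^0\otimes\xi_j^0$ is
$$a^2\operatorname{diag}\big(\tfrac12+2\epsilon^2,\ \tfrac12(1-\epsilon^2)\big).$$
Fix $\epsilon<1$ so that the ratio of these entries is below $10^{-3}$. Let $x_j$ track, by Lemma 8, the curve
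$$\xi_j(t)=e^{i\gamma_j(t)}\xi_j^0(t).$$

When a command arrives, turn the major axis to the commanded line, through an angle at most $\pi$. Use a fixed smooth profile stretched over a time $T_j'$, and then keep $\gamma_j$ constant. For large $R_j$, and then large $T_j'$, (4.6) holds. Moreover $|\dot\xi_j|$ and the oscillation of $\xi_j\times\dot\xi_j$ are as small as we wish.

For large $R_j$, the tensor $I_{j-1}$ and the tracking error are negligible compared with $\mu_j\,\xi_j\otimes\xi_j$. Take $T_j$ much larger than $T_j'$ and the period of the ellipse. Then $(A_j)$ holds. Put $\bar R_j=2\max|\xi_j^0|$.

This chooses the constants level by level, from $j=3$ to $j=n$.

### 4.3. Proof of Theorem 2

Take $R=R_n$, take $\beta\le\beta_n$ small, and put $\xi_n=\xi$. Give each $x_j$, $j\ge3$, the initial data of $\xi_j$.

Suppose $\Gamma_k$ has been constructed, and pick one of its solutions. Use it to make the observations at all sampling times up to $\tau_k$ that have not yet been treated. Treat these times in increasing order and, at equal times, from the outermost level inwards.

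Lemma 8 at level $j$ issues a command to level $j-1$. If $j>3$, this command determines $\xi_{j-1}$ until the next one. The commands that reach the core decide whether the next excursion is short or long. Lemma 7 then gives $\Gamma_{k+1}$.

It remains to verify (4.1). Every solution in $\Gamma_k$ obeys all earlier decisions, and all observations are valid for it by Lemma 7(3). Apply successively $(A_2)$, Lemma 8 at level $3$, $(A_3)$, and so on. This gives
$$|x_j-\xi_j|+|\dot x_j-\dot\xi_j|\le C_j'|\xi_j|^{-4}\qquad(0\le t\le\tau_k,\ 3\le j\le n).\tag{4.8}$$
So the first line of (4.1) holds with a margin.

For the second line, use conservation of
$$\mu_1H+\sum_{j\ge3}\Big(\frac{\mu_j|\dot x_j|^2}2-\sum_{i<j}\frac{m_im_j}{|Q_i-Q_j|}\Big)\qquad\text{and}\qquad\mu_1J+\sum_{j\ge3}\mu_j\,x_j\times\dot x_j.$$
Each term of the first sum is as small as we wish. By (4.8),
$$x_j\times\dot x_j=\xi_j\times\dot\xi_j+O(C_j'R_j^{-3}),$$
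so each term of the second sum has oscillation as small as we wish. With the constants chosen accordingly, the second line of (4.1) holds up to $\tau_k$ with $\eta_1/2$ in place of $\eta_1$.

The time $t_{k+1}-\tau_k$ is bounded by a constant depending only on the core. The outer accelerations, and $\dot H$ and $\dot J$, tend to zero as $R_3\to\infty$. Hence (4.1) persists until $t_{k+1}$, and the induction continues.

A point of $\bigcap_k\Gamma_k$ gives a solution satisfying (4.8) for all $t\ge0$. Its core stays in a fixed compact collision-free set. Together with (4.1), this gives the bounds on the mutual distances.

Finally, perform the construction from the initial times $-1,-2,\dots$, with the same constants. The resulting states at time $0$ lie in a compact collision-free set. Any limit of them gives a solution that satisfies the estimates on all of $\mathbb R$. This proves Theorem 2 and, by the Corollary, Theorem 1. ∎
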